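\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\pagestyle{plain}
\title{On two-sided cells of bimodules over truncated polynomial algebras and abelian defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the two-sided cells of regular bimodules in the $2$-category of finite dimensional algebras. We show that the algebras $\Bbbk[x]/(x^n)$ form a strict chain and that, in characteristic zero, the two-sided order on self-injective algebras of finite representation type is given by the Coxeter number. For bimodules which are projective on both sides, we find a monotone numerical invariant of truncated polynomial algebras in any number of variables. We use it to prove that two blocks of finite groups with abelian defect groups are separably equivalent if and only if their defect groups are isomorphic.
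\end{abstract}

\maketitle

\section{Motivation, introduction and description of the results}

Simple transitive $2$-representations are sorted by their apexes, so their study begins with the two-sided cells of the $2$-category in question. For the $2$-category of all bimodules over the dual numbers, the cells were found in \cite{Jo1}. The simple transitive $2$-representations with finite apex were investigated in \cite{Jo2}, and their classification was completed in \cite{JS}. All this work relies on a list of the indecomposable bimodules. Such a list is out of reach for most algebras, and already for $\Bbbk[x]/(x^3)$. To go further, one needs ways of separating cells which do not depend on a classification of bimodules.

The basic cells to compare are those of regular bimodules. For algebras $A$ and $B$, one writes $B\geq_J A$ if $B$ is a direct summand of $N\otimes_AM$ for some bimodules $M$ and $N$. The resulting equivalence relation on algebras is the subject of \cite{Jo3}, where it is shown to preserve the representation type. If $M$ and $N$ are required to be projective on both sides, one obtains \emph{separable equivalence}, in the sense of Kadison \cite{Ka} and Linckelmann \cite{Li1}.

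Separable equivalence is of particular interest for finite groups, since every block is separably equivalent to the group algebra of its defect group. This raises the question, which goes back to Linckelmann, of how much the separable equivalence class of a block remembers about the defect group, cf.\ \cite{Li1,Pe}. It remembers the $p$-rank and the representation type. Peacock \cite{Pe} used the representation type of related categories to separate several small cyclic groups. We are not aware of any earlier result which separates all cyclic $p$-groups, or all algebras $\Bbbk[x]/(x^n)$.

Theorem~\ref{main}, stated in Subsection~\ref{s-main}, answers the question for all abelian defect groups: two blocks with abelian defect groups are separably equivalent exactly when these groups are isomorphic. For Morita equivalences, compare the work of Bessenrodt \cite{Be}. Some hypothesis on the groups is needed, as there are non-isomorphic $2$-groups with isomorphic group algebras \cite{GMR}. The theorem also determines the order $\geq_J$ on the algebras $\Bbbk[x]/(x^n)$ and, in characteristic zero, on all self-injective algebras of finite representation type. We do not decide whether separably equivalent blocks with non-abelian defect groups have the same defect.

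The proofs use a common idea. A relation $B\geq_JA$ produces a non-zero trace. We rescale the variables by powers of a parameter, and show that the rescaled trace has no pole by constructing an invariant lattice. In several variables, the trace is written in the Kapustin--Li form \cite{KL,PV}, which is also used for quantum dimensions of matrix factorizations in \cite{CM}. Our numerical invariant is a relative of the central charge. In characteristic zero, a \emph{graded} matrix factorization of non-zero quantum dimension forces equality of central charges \cite{CR}. Our bimodules carry no grading, and the characteristic is arbitrary. The one-variable inequality was suggested by the description of cohomology annihilators of plane curves in \cite{Es}.

Section~\ref{s2} collects preliminaries. The four statements of Theorem~\ref{main} are proved in Subsection~\ref{s-i} and in Sections~\ref{s4}, \ref{s5} and \ref{s6}, respectively.

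\section{Preliminaries}\label{s2}

We work over an algebraically closed field $\Bbbk$. The algebras which we compare, and their bimodules, are finite dimensional.

\subsection{The two-sided order}
For indecomposable bimodules $X$ and $Y$, we write $Y\geq_JX$ if $Y$ is a direct summand of a tensor product $H_1\otimes X\otimes H_2$ of bimodules. The classes of the associated equivalence relation $\sim_J$ are the \emph{two-sided cells}. For algebras, $B\geq_JA$ means that the $B$-$B$-bimodule $B$ is a direct summand of $N\otimes_AM$, for some bimodules ${}_AM_B$ and ${}_BN_A$.

In this situation, every indecomposable $B$-$B$-bimodule $X$ is a summand of $N\otimes_A(M\otimes_BX\otimes_BN)\otimes_AM$. Hence it lies in the cell of some summand of $M\otimes_BX\otimes_BN$. So the poset of cells of $B$-mod-$B$ embeds into that of $A$-mod-$A$, and the two posets are isomorphic if $A\sim_JB$.

\subsection{Separable equivalence}\label{s-sep}
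We say that $B$ \emph{separably divides} $A$ if $M$ and $N$ above can be chosen projective as left and as right modules. Two algebras are \emph{separably equivalent} if each separably divides the other. We use the following standard examples.
\begin{enumerate}[(S1)]
\item Morita equivalent algebras are separably equivalent. So are $A$ and a skew group algebra $A*\Gamma$, if $\Gamma$ is finite of order invertible in $\Bbbk$.
\item A stable equivalence of Morita type is a separable equivalence. By \cite{Ri}, this applies to derived equivalent self-injective algebras.
\item A block of a finite group with defect group $P$ is separably equivalent to $\Bbbk P$, see \cite{Li1,Li2}.
\end{enumerate}

\subsection{Valuations and differential forms}\label{s-val}
Let $K$ be a finitely generated extension of $\Bbbk$ of transcendence degree $s$. A \emph{divisorial valuation} $v$ of $K$ is a positive rational multiple of the order of vanishing along a prime divisor on a smooth model of $K$. Choose elements $\nu_1,\dots,\nu_s$ of its valuation ring whose differentials form a basis of the module of differentials, with $\nu_1$ a uniformizer. For $\omega\in\Omega^s_K$, put
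\[
a_v(\omega)=v(g),\qquad\text{where}\quad
\omega=g\,\frac{d\nu_1}{\nu_1}\wedge d\nu_2\wedge\dots\wedge d\nu_s .
\]
Thus $\omega$ is regular along the divisor if and only if $a_v(\omega)>0$. We need two standard facts, valid in every characteristic.
\begin{enumerate}[(V1)]
\item Let $v$ be the monomial valuation which gives positive integral weights to local equations of a smooth subvariety $Z$ of a smooth model. Then $v$ is divisorial. If $\omega$ has neither a zero nor a pole at the generic point of $Z$, then $a_v(\omega)$ is the sum of the weights.
\item Let $K/K_0$ be a finite, possibly inseparable, extension of such fields. There is a non-zero $K_0$-linear map $\mathrm{Tr}:\Omega^s_K\to\Omega^s_{K_0}$ which, for every finite morphism $\pi:X\to X_0$ of smooth models, induces an isomorphism $\pi_*\omega_X\cong\mathcal{H}om(\pi_*\mathcal{O}_X,\omega_{X_0})$. This is duality for finite morphisms, see \cite[Chapter~III]{Ha} and \cite{Lip}.
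\end{enumerate}

\section{Truncated polynomial algebras and the main result}

\subsection{Truncated polynomial algebras}
Put $D_n=\Bbbk[x]/(x^n)$ for $n\geq1$. For non-empty tuples $\bm=(m_1,\dots,m_r)$ and $\bn=(n_1,\dots,n_s)$ of integers greater than $1$, put
\[
D_\bm=\Bbbk[x_1,\dots,x_r]/(x_1^{m_1},\dots,x_r^{m_r}),\qquad
D_\bn=\Bbbk[y_1,\dots,y_s]/(y_1^{n_1},\dots,y_s^{n_s}).
\]
The socle of $D_\bm$ is spanned by $x^{\bm-1}=\prod_ix_i^{m_i-1}$, and the coefficient of this monomial is a symmetrizing form. In characteristic $p$, the group algebras of non-trivial abelian $p$-groups are the algebras $D_\bm$ for which all $m_i$ are powers of $p$. We define
\[
w(\bm)=\sum_{i=1}^r\Big(1-\frac1{m_i}\Big).
\]

The stable Auslander--Reiten quiver of a connected, non-simple, self-injective algebra $A$ of finite representation type is a quotient of $\mathbb{Z}\Delta$ for a Dynkin diagram $\Delta$, called the \emph{type} of $A$. We denote the Coxeter number of $\Delta$ by $h(A)$. For example, $D_n$ has type $\mathrm{A}_{n-1}$, so $h(D_n)=n$.

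\subsection{The main result}\label{s-main}

\begin{theorem}\label{main}
{\hspace{1mm}}
\begin{enumerate}[$($i$)$]
\item We have $D_n\geq_JD_m$ if and only if $n\leq m$.
\item Let $\Bbbk$ have characteristic $0$, and let $A$ and $B$ be connected, non-simple, self-injective algebras of finite representation type. Then $B\geq_JA$ if and only if $h(B)\leq h(A)$. If $h(A)=h(B)$, then $A$ and $B$ are separably equivalent.
\item If $D_\bn$ separably divides $D_\bm$, then $w(\bn)\leq w(\bm)$.
\item Let $\Bbbk$ have characteristic $p>0$. Two blocks of finite groups with abelian defect groups are separably equivalent if and only if their defect groups are isomorphic.
\end{enumerate}
\end{theorem}

By (i), the quotients $D_1,\dots,D_m$ of $D_m$ lie in $m$ different idempotent cells of $D_m$-mod-$D_m$. For $m=2$, these are the $\Bbbk$-split cell and the band cell from \cite{Jo2}. By (ii), the poset of cells of $A$-mod-$A$ depends only on $h(A)$. From (iv) and (S2) we get the following.

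\begin{cor}
If two blocks with abelian defect groups are derived equivalent, or stably equivalent of Morita type, then their defect groups are isomorphic.
\end{cor}

\subsection{A trace criterion}
Let $B=D_\bn$. For an $A$-$B$-bimodule $M$, we denote by $Y_j\in\End_A(M)$ the action of $y_j$, and put $Y^{\bn-1}=\prod_jY_j^{n_j-1}$.

\begin{lemma}\label{crit}
Assume that $B$ is a direct summand of $N\otimes_AM$.
\begin{enumerate}[$($i$)$]
\item There is a linear form $\Phi$ on $\End_A(M)$ which vanishes on all commutators $[Y_j,g]$ and satisfies $\Phi(Y^{\bn-1})\neq0$.
\item If $A=D_\bm$ and $M$ is free over $A$, then there is a bimodule endomorphism $\phi$ of $M$ with $\tr_A(\phi Y^{\bn-1})=x^{\bm-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in N\otimes_AM$ be the image of $1\in B$, and let $\varepsilon$ be the projection onto $B$. Put $\pi(g)=\varepsilon((1\otimes g)u)$. Since $y_ju=uy_j$, we have $\pi(Y_jg)=y_j\pi(g)=\pi(gY_j)$. Also $\pi(1)=1$. The composition of $\pi$ with the symmetrizing form of $B$ is the form required in (i).

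In the situation of (ii), let $t$ be the symmetrizing form of $A$. The pairing $t(\tr_A(\phi g))$ on $\End_A(M)$ is perfect, so $\Phi(g)=t(\tr_A(\phi g))$ for some $\phi$. By (i), $\phi$ commutes with all $Y_j$, and $\tr_A(\phi Y^{\bn-1})\neq0$. Every non-zero ideal of $A$ contains $x^{\bm-1}$, so it remains to multiply $\phi$ by a suitable element of $A$.
\end{proof}

\begin{rmk}
Separable division does not bound the order of a $p$-group. Let $p=2$, let $A=D_{(2,2)}$, and let $q\geq2$ be a power of $2$. The algebra $M=A[y]/(y^q+x_1y+x_2)$ equals $\Bbbk[x_1,y]/(x_1^2,y^{2q})$, so it is free over both $A$ and $B=D_{2q}$. Newton's identities give $\tr_A(y^{2q-1})=x_1x_2$. Therefore $g\mapsto t(\tr_A(g\,\cdot\,))$ is a bimodule map $\End_A(M)\to B^*\cong B$ which sends $1$ to a generator. As $\End_A(M)=\Hom_A(M,A)\otimes_AM$, the group algebras of arbitrarily large cyclic $2$-groups separably divide that of the Klein four group.
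\end{rmk}

\subsection{Proof of Theorem~\ref{main}(i)}\label{s-i}
If $n\leq m$, then $D_n\otimes_{D_m}D_n\cong D_n$. Assume now that $n>m$ and $D_n\geq_JD_m$. Let $x$ and $y$ be the operators by which the two generators act on $M$. Write the form from Lemma~\ref{crit}(i) as $\Phi(g)=\tr(Tg)$, with $T\in\End_\Bbbk(M)$. Then $[T,y]$ is orthogonal to the centralizer of $x$ under the trace form, and hence lies in $[x,\End_\Bbbk(M)]$. Thus, for some $U$,
\[
[x,y]=0,\quad x^m=y^n=0,\quad [T,y]+[x,U]=0,\quad \tr(Ty^{n-1})\neq0 .
\]

Since $\frac1m+\frac{n-1}n>1$, there is a positive integer $c$, non-zero in $\Bbbk$, such that $a=\lfloor c/m\rfloor$ and $b=\lfloor c/n\rfloor$ satisfy $a+(n-1)b>c$. On the lattice $L=M\otimes\Bbbk[[z]]$, consider $X=x+z^cT$ and $Y=y+z^cU$. Then
\[
X^m,\,Y^n\in z^c\End(L),\qquad [X,Y]\in z^{2c}\End(L).
\]
Put $X_1=z^{-a}X$ and $Y_1=z^{-b}Y$. Then $X_1^m$ and $Y_1^n$ preserve $L$. Moreover, reordering a product of at most $m$ factors $X_1$ and at most $n$ factors $Y_1$ changes it by an operator which preserves $L$. It follows that the lattice
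\[
L'=\sum_{0\leq i<m,\ 0\leq j<n}X_1^iY_1^jL
\]
is stable under $X_1$ and $Y_1$.

Choose a basis of $L$ which becomes a basis of $L'$ after its elements are multiplied by powers of $z$. Let $\nabla$ act as $z\frac{d}{dz}$ on coordinates in this basis. Then $\nabla$ preserves $L$ and every $z^kL'$. The operator $\nabla_0=1\otimes z\frac{d}{dz}$ equals $\nabla+C$ for some $C\in\End(L)$, and $[\nabla_0,X]=cz^cT$. Hence
\[
cz^c\tr(TY^{n-1})=\tr([\nabla,X]Y^{n-1})+\tr(C[X,Y^{n-1}]).
\]
The operator in the first trace on the right maps $L'$ into $z^{a+(n-1)b}L'$. The second trace is divisible by $z^{2c}$. So the right hand side is divisible by $z^{c+1}$, which contradicts $\tr(Ty^{n-1})\neq0$. This proves Theorem~\ref{main}(i).

\section{Self-injective algebras of finite representation type}\label{s4}

In this section $\Bbbk$ has characteristic $0$, and all algebras are as in Theorem~\ref{main}(ii). We assemble known results to show that $A$ is separably equivalent to $D_{h(A)}$. An analogous statement for simple singularities appears in \cite{CRR}.

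\begin{lemma}\label{type}
Two algebras of the same type $\Delta$ are separably equivalent.
\end{lemma}

\begin{proof}
We may assume that the algebras are basic. By the classification surveyed in \cite{Sk}, each of them is standard and has the form $\widehat H/\Gamma$. Here $\widehat H$ is the repetitive algebra of a tilted algebra of type $\Delta$, and $\Gamma$ is an admissible infinite cyclic group of automorphisms. The stable Auslander--Reiten quiver is $\mathbb{Z}\Delta/\Gamma$.

The translation $\tau$ generates a subgroup of finite index in the automorphism group of $\mathbb{Z}\Delta$. So, for every sufficiently divisible $e$, there is a subgroup $\Gamma'$ of finite index in $\Gamma$ such that $\widehat H/\Gamma'$ has stable quiver $\mathbb{Z}\Delta/\langle\tau^e\rangle$. The algebra $\widehat H/\Gamma$ is Morita equivalent to $(\widehat H/\Gamma')*(\Gamma/\Gamma')$. By (S1), we may therefore assume that our two algebras have the same stable quiver. Standard algebras with the same stable quiver are derived equivalent by \cite{As}, and (S2) applies.
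\end{proof}

\begin{lemma}\label{mckay}
Let $\Delta$ be of type $\mathrm D$ or $\mathrm E$, with Coxeter number $h$. Then some algebra of type $\Delta$ is separably equivalent to an algebra of type $\mathrm{A}_{h-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the fusion category of quantum $\mathfrak{sl}_2$ at level $h-2$, and $V$ its self-dual generator. For each Dynkin diagram $\Delta'$ with Coxeter number $h$, there is an indecomposable semisimple $\mathcal{C}$-module category $\mathcal{M}_{\Delta'}$ on which $V$ acts by the adjacency matrix of $\Delta'$, see \cite{Os,EO}. Consider the graded algebra $Z=\mathbf{1}\oplus V\oplus\mathbf{1}$ in $\mathcal{C}$, where $V\otimes V\to\mathbf{1}$ is the evaluation.

The free $Z$-modules on the simple objects of $\mathcal{M}_{\Delta'}$ add up to a projective generator for the category of $Z$-modules in $\mathcal{M}_{\Delta'}$. Its endomorphism algebra has an idempotent for each vertex, two opposite arrows of degree $1$ for each edge, and a loop of degree $2$ at each vertex. By adjunction, the product of two opposite arrows is a non-zero multiple of the loop. As $\Delta'$ is a tree, this is the zigzag algebra $Z_{\Delta'}$. It is the trivial extension of a path algebra of $\Delta'$, see \cite{HK}, and so has type $\Delta'$.

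Take a non-zero module functor $F:\mathcal{M}_{\mathrm{A}_{h-1}}=\mathcal{C}\to\mathcal{M}_\Delta$, with right adjoint $G$. The categories of module endofunctors are semisimple with simple unit, see \cite{ENO}. Hence the identity functors are direct summands of $GF$ and $FG$ as module functors. On $Z$-modules, $F$ and $G$ induce exact functors which preserve free modules. They are thus given by bimodules which are projective on both sides, and these give the required separable equivalence.
\end{proof}

By Lemmas~\ref{type} and \ref{mckay}, $A$ is separably equivalent to $D_{h(A)}$. Together with Theorem~\ref{main}(i), this proves Theorem~\ref{main}(ii).

\section{The weight inequality}\label{s5}

\subsection{Factorizations}
Fix $\bm$ and $\bn$. By a \emph{base} we mean a regular noetherian $\Bbbk$-domain $R$ of finite Krull dimension, together with elements $\mu_1,\dots,\mu_s$ and $\Bbbk$-derivations $\delta_1,\dots,\delta_s$. The \emph{standard base} is the polynomial ring $\Bbbk[\mu]$, with $\delta_j=\partial/\partial\mu_j$. Let $\Lambda$ be the exterior algebra on odd generators $e_1,\dots,e_r$, and put
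\[
\cA_R=\Lambda\otimes R[x_1,\dots,x_r,y_1,\dots,y_s],\qquad W=\sum_j\mu_jy_j^{n_j}.
\]
Let $\partial$ be the odd $R[x,y]$-linear derivation of $\cA_R$ with $\partial e_i=x_i^{m_i}$. From now on, brackets denote supercommutators.

\begin{definition}
A \emph{factorization} over $R$ is a finitely generated $\mathbb{Z}/2$-graded $\cA_R$-module $P$ with an odd operator $d$ such that
\[
d(ap)=\partial(a)p+(-1)^{|a|}a\,d(p)\qquad\text{and}\qquad d^2=W.
\]
Morphisms are even $\cA_R$-linear maps which commute with $d$. A factorization is \emph{projective} or \emph{free} if it is so as a module. It is \emph{trivial} if it has a basis of the form $b_1,db_1,\dots,b_q,db_q$.
\end{definition}

A morphism from a trivial factorization is given by arbitrary images, of the right parity, for the $b_k$. In a basis of a free factorization we write $d=\partial+\Theta_0+\Theta_+$. Here the matrix $\Theta_0$ does not involve the $e_i$, and the entries of $\Theta_+$ lie in the ideal generated by the $e_i$.

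We use two gradings. The \emph{weight} of $x_i$, $y_j$, $e_i$ and $\mu_j$ is $\frac1{m_i}$, $\frac1{n_j}$, $\frac12$ and $0$, respectively. Over the standard base, the \emph{degree} of these elements is $0$, $0$, $-1$ and $2$. In a factorization graded by weight, $d$ has weight $\frac12$. In one graded by degree, $d$ has degree $1$.

\subsection{Traces}
Let $\phi$ be an endomorphism of a projective factorization $P$. The quotient $\overline P$ of $P$ by all $e_i$ and $x_i^{m_i}$ is a projective module over $D_\bm\otimes R[y]$, and $d$ acts on it linearly. Choose even connections on $\overline P$ along the derivations $\partial/\partial y_j$ and $\delta_j$, where $\delta_j$ kills $x$ and $y$. Denote their commutators with $d$ by $\xi_j$ and $\eta_j$, respectively. Put
\[
\chi(P,\phi)=\str(\phi\,\xi_1\cdots\xi_s\,\eta_1\cdots\eta_s)\big|_{y=0}\ \in\ D_\bm\otimes R .
\]
If $P$ has a chosen basis, we may take $\xi_j$ and $\eta_j$ to be the derivatives of the matrix of $d$. Clearly, $\chi$ is $R$-linear in $\phi$ and commutes with homomorphisms of bases.

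\begin{lemma}\label{chi}
{\hspace{1mm}}
\begin{enumerate}[$($i$)$]
\item The element $\chi(P,\phi)$ does not depend on the connections.
\item It is additive on short exact sequences of projective factorizations with compatible endomorphisms. If $P=\bigoplus_kP_k$, then $\chi(P,\phi)=\sum_k\chi(P_k,\phi_{kk})$.
\item It vanishes if $P$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $W$ and its derivatives vanish at $y=0$. So, at $y=0$, all of $\phi$, $\xi_j$ and $\eta_j$ supercommute with $d$. Changing one connection changes one factor by a bracket with $d$. It therefore changes the whole product by a bracket with $d$, whose supertrace is zero. This proves (i).

For (ii), split the sequence as a sequence of modules and use direct sums of connections. All operators are then block triangular. In the case of a direct sum of factorizations, the $\xi_j$ and $\eta_j$ are block diagonal.

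For (iii), the entries of $d$ in the basis $b_k,db_k$ are $0$, $1$ and $W$. So all $\xi_j$ vanish at $y=0$.
\end{proof}

\subsection{Integrality}
The next proposition is our main tool. Note that it makes no assumption on $\Theta_0$. Resolutions like the one in its proof are standard in the theory of coherent matrix factorizations, cf.\ \cite{EP}.

\begin{prop}\label{integral}
Let $R$ be a base and $0\neq z\in R$. Let $\phi$ be an endomorphism of a free factorization $P$ over $R[z^{-1}]$. Assume that, in some basis, the entries of $\Theta_+$ and of $\phi$ lie in $\cA_R$. Then there is a projective factorization $Q$ over $R$, with an endomorphism $\psi$, such that
\[
\chi(P,\phi)=\pm\chi(Q,\psi)\in D_\bm\otimes R.
\]
If all data are homogeneous for additional gradings, with $\phi$ of degree zero, then $(Q,\psi)$ can be chosen in the same way.
\end{prop}

\begin{proof}
Let $L$ be the $R[x,y]$-span of the basis, and put $P^\circ=\Lambda\otimes L$. Then $P_0=P^\circ+dP^\circ$ is an $\cA_R$-submodule of $P$ which is stable under $d$ and $\phi$, and $P_0[z^{-1}]=P$. Since $\partial+\Theta_+$ preserves $P^\circ$, we have
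\[
P_0=\Lambda\otimes(L+\Theta_0L).
\]
The ring $R[x,y]$ has finite global dimension. So $P_0$ has finite projective dimension over $\cA_R$.

A choice of generators gives a surjection $G\to P_0$ from a trivial factorization, and $\phi$ lifts to an endomorphism of $G$. Let $(P_1,\phi_1)$ be the kernel with the restricted endomorphism. Repeating this gives pairs $(P_k,\phi_k)$, and $P_k$ is projective for large $k$. After inverting $z$, all $P_k$ are projective. Lemma~\ref{chi} now gives $\chi(P_k[z^{-1}],\phi_k)=(-1)^k\chi(P,\phi)$. In the graded case, choose the generators and the lifts homogeneous.
\end{proof}

\subsection{The factorization of a bimodule}

\begin{lemma}\label{koszul}
If $D_\bn$ separably divides $D_\bm$, then there is a free factorization $P$ over the standard base, graded by degree, with an endomorphism $\phi$ of degree $0$ such that $\chi(P,\phi)=\pm x^{\bm-1}$.
\end{lemma}

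\begin{proof}
Take $M$ and $\phi$ from Lemma~\ref{crit}(ii). Let $\theta_1,\dots,\theta_s$ be exterior generators of degree $-1$, with contractions $\theta_j^*$. On $\overline P=M\otimes\Bbbk[y,\mu]\otimes\bigwedge(\theta_1,\dots,\theta_s)$, put
\[
\overline d=\sum_j\Big((y_j-Y_j)\,\theta_j^*+\mu_j\sum_{a+b=n_j-1}y_j^aY_j^b\,\theta_j\Big).
\]
Then $\overline d^{\,2}=W$, because $Y_j^{n_j}=0$, and $\phi$ commutes with $\overline d$. At $y=0$ we have
\[
\xi_j=\theta_j^*+\mu_jY_j^{n_j-2}\theta_j,\qquad \eta_j=Y_j^{n_j-1}\theta_j .
\]
So the supertrace in the definition of $\chi$ is $\pm\tr_{D_\bm}(\phi Y^{\bn-1})=\pm x^{\bm-1}$.

It remains to lift $\overline d$ and $\phi$ to matrices over $\cA=\cA_{\Bbbk[\mu]}$. We use that $(\cA,\partial)$ is a Koszul resolution of $D_\bm\otimes\Bbbk[y,\mu]$. Let $\Theta$ be any lift of $\overline d$ of degree $1$, and put $\rho=\partial\Theta+\Theta^2-W$. Then $\partial\rho+[\Theta,\rho]=0$. Let $\rho_k$ be the component of $\rho$ of lowest exterior degree $k$ in the $e_i$. If $k>0$, then $\partial\rho_k=0$. If $k=0$, then $\rho_k$ vanishes modulo the $x_i^{m_i}$. In both cases $\rho_k=\partial\epsilon$, where $\epsilon$ has exterior degree $k+1$. Replacing $\Theta$ by $\Theta-\epsilon$ increases $k$. After finitely many steps $\rho=0$. The same argument, with $\rho=\partial\phi+[\Theta,\phi]$, lifts $\phi$.
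\end{proof}

\begin{prop}\label{limit}
Assume that $D_\bn$ separably divides $D_\bm$. Then $w(\bn)\leq w(\bm)$. If equality holds, then there is a free factorization $Q$ over the standard base, graded by both degree and weight, with an endomorphism $\psi$ of degree and weight $0$ such that $\chi(Q,\psi)\neq0$.
\end{prop}

\begin{proof}
Take $(P,\phi)$ from Lemma~\ref{koszul}, with $d=\partial+\Theta$. Let $c$ be a common multiple of $2$ and of all $m_i$ and $n_j$. Use the base $R=\Bbbk[\mu,z]$, where $\delta_jz=0$, and where $z$ has degree $0$ and weight $-\frac1c$. Consider the substitution
\[
\sigma:\quad x_i\mapsto z^{c/m_i}x_i,\qquad y_j\mapsto z^{c/n_j}y_j,\qquad e_i\mapsto z^{c/2}e_i .
\]
It satisfies $\sigma\partial=z^{c/2}\partial\sigma$ and $\sigma W=z^cW$. Hence $\partial+z^{-c/2}\sigma(\Theta)$ defines a free factorization $P'$ over $R[z^{-1}]$, with the endomorphism $\sigma(\phi)$. It is graded by weight if we give the basis weight $0$. The entries of $z^{-c/2}\sigma(\Theta_+)$ and of $\sigma(\phi)$ lie in $\cA_R$.

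Under this operation, $\xi_j$ acquires the factor $z^{c/n_j-c/2}$ and $\eta_j$ acquires the factor $z^{-c/2}$. Thus
\[
\chi(P',\sigma(\phi))=\pm z^{-cw(\bn)}\sigma(x^{\bm-1})=\pm z^{c(w(\bm)-w(\bn))}x^{\bm-1}.
\]
By Proposition~\ref{integral}, the exponent of $z$ is non-negative. If it is zero, take the pair provided by that proposition and set $z=0$. The result has trace $\pm x^{\bm-1}$. It is projective and bigraded over $\cA_{\Bbbk[\mu]}$, and hence free.
\end{proof}

This proves Theorem~\ref{main}(iii).

\section{Abelian defect groups are separable invariants}\label{s6}

The number $w(\bm)$ and the length of $\bm$ do not determine $\bm$. For instance, they agree for $(2,8,8)$ and $(4,4,4)$. We therefore study the case of equality in Proposition~\ref{limit}.

In this section $\Bbbk$ has characteristic $p$, and $m_1\leq\dots\leq m_r$ and $n_1\leq\dots\leq n_s$ are powers of $p$. We assume that $D_\bn$ separably divides $D_\bm$ and that $w(\bn)=w(\bm)$, and we fix $(Q,\psi)$ from Proposition~\ref{limit}. Put $K_0=\Bbbk(\mu_1,\dots,\mu_s)$ and $d\mu=d\mu_1\wedge\dots\wedge d\mu_s$.

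From now on, factorizations are free and graded by weight, with the base in weight $0$, and endomorphisms have weight $0$. Then $\chi(P,\phi)$ has weight $w(\bn)=w(\bm)$, so it is a multiple of $x^{\bm-1}$. We identify it with the coefficient, and write $\chi(\phi)$ for $\chi(Q\otimes K_0,\phi)$.

\subsection{Eisenbud operators}\label{s-eis}
For a factorization $P$, let $H(P)$ be the cohomology of the complex $P/(x,y,e)P$. Choose a homogeneous basis, let $\partial/\partial e_i$ act on coordinates, and put
\[
\lambda_i=[\partial/\partial e_i,\,d].
\]
These are the operators of \cite{Ei}. Since $\partial/\partial e_i$ supercommutes with $\partial$ and kills $W$, each $\lambda_i$ is an endomorphism of $P$. On $H(P)$, it acts by the coefficient of $e_i$ in $\Theta_+$.

A change of basis alters $\partial/\partial e_i$ by a linear map, so the action of $\lambda_i$ on $H(P)$ does not depend on the basis. For any endomorphism $\phi$, the bracket $[\lambda_i,\phi]$ is, up to sign, the bracket of $d$ with the linear map $[\partial/\partial e_i,\phi]$. So $\lambda_i$ commutes with $\phi$ on $H(P)$.

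If $m_i=2$, then $p=2$, and $\partial/\partial x_i$ also commutes with $\partial$. The same arguments apply to the odd operator $\kappa_i=[\partial/\partial x_i,d]$, which has weight $0$. The coefficient of $x_i^2$ in the equation $d^2=W$ shows that $\kappa_i^2=\lambda_i$ on $H(P)$.

\subsection{Changes of coordinates}
We call $(\lambda',\mu')$ \emph{admissible} if
\[
\lambda_i'\in\lambda_i+\sum_{l<i}\Bbbk\lambda_l,\qquad
\mu_j'\in\mu_j+\sum_{l<j}\Bbbk\mu_l,\qquad
\mu_j'=\mu_j\ \text{ whenever }n_j=2 .
\]

\begin{lemma}\label{coord}
{\hspace{1mm}}
\begin{enumerate}[$($i$)$]
\item Replacing the $\partial/\partial\mu_j$ by derivations $\delta_l$ of $K_0$ multiplies $\chi(\phi)$ by $\det(\delta_l\mu_j)$.
\item For admissible $(\lambda',\mu')$, there is a weight-preserving change of the generators $x$, $y$ and $e$ which replaces $(\lambda,\mu)$ by $(\lambda',\mu')$. It multiplies $\chi(\phi)$ by an element of $\Bbbk^\times$.
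\end{enumerate}
\end{lemma}

\begin{proof}
Use a basis of $Q$, and expand $d^2=W$ on $\overline Q$ to second order, first in $y$ and then in $\mu$. At $y=0$, and modulo brackets with $d$, we get
\[
\Big(\sum_ju_j\xi_j\Big)^2=\sum_{n_j=2}\mu_ju_j^2,\qquad\Big(\sum_ju_j\eta_j\Big)^2=0
\]
for indeterminates $u_j$. So the $\eta_j$ satisfy the relations of an exterior algebra, and so do the $\xi_j$ with $n_j>2$. The first of these facts proves (i).

For (ii), write $\mu_j=\mu_j'+\sum_{l<j}c_{jl}\mu_l'$, and put
\[
y_l'=y_l+\sum_{j>l}c_{jl}^{1/n_l}\,y_j^{n_j/n_l}.
\]
Then $W=\sum_l\mu_l'(y_l')^{n_l}$. The Jacobian matrix at $y=0$ is unitriangular, and it only mixes variables having the same exponent, greater than $2$. Hence $\xi_1\cdots\xi_s$ is unchanged modulo brackets with $d$.

Similarly, write $\lambda_i=\lambda_i'+\sum_{l<i}b_{il}\lambda_l'$. Define $x_l'$ by the analogous formula, and put $e_l'=e_l+\sum_{i>l}b_{il}e_i$. Then $\partial e_l'=(x_l')^{m_l}$, and the new Eisenbud operators are the $\lambda_l'$. This change only rescales the generator of the socle of $D_\bm$.
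\end{proof}

\subsection{A valuative estimate}
We use the convention $v(0)=\infty$.

\begin{lemma}\label{estimate}
Let $v$ be a divisorial valuation of $K_0$, extended to an algebraic closure, and let $\phi$ be an endomorphism of $Q\otimes K_0$. Then
\[
a_v\big(\chi(\phi)\,d\mu\big)\ \geq\ \min\Big\{v(\bar\phi)+\sum_i\Big(1-\frac1{m_i}\Big)v(\bar\lambda_i)+\sum_j\frac{v(\mu_j)}{n_j}\Big\},
\]
where $(\bar\phi,\bar\lambda_1,\dots,\bar\lambda_r)$ runs through the joint eigenvalues of $\phi,\lambda_1,\dots,\lambda_r$ on $H(Q\otimes K_0)$. In particular, $\chi(\phi)=0$ if $\phi$ acts nilpotently on this space.
\end{lemma}

\begin{proof}
Choose $\nu_1,\dots,\nu_s$ as in Subsection~\ref{s-val}. We compute $\chi$ with the derivations $\delta_1=\nu_1\partial/\partial\nu_1$ and $\delta_j=\partial/\partial\nu_j$ for $j>1$. By Lemma~\ref{coord}(i), the left hand side then becomes $v(\chi(\phi))$.

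We first enlarge the field. Rescale $v$ so that $v(\nu_1)$ and all finite numbers among $v(\bar\phi)$, $v(\bar\lambda_i)/m_i$ and $v(\mu_j)/n_j$ are integers. Extend $v$ to $K_0(z)$ by $v(\sum_ka_kz^k)=\min_k(v(a_k)+k)$. Let $F$ be the completion and $R$ its valuation ring, so that $F=R[z^{-1}]$. Extend the derivations by $\delta_jz=0$. They do not decrease $v$, and hence act on $F$ and preserve $R$.

Next we decompose $Q\otimes F$. The operators $\phi$ and $\lambda_i$ generate a finite dimensional $F$-algebra, whose image in $\End_F(H(Q\otimes F))$ is commutative. Lifting the primitive idempotents of this image decomposes $Q\otimes F$ into summands $P$ such that the joint eigenvalues on each $H(P)$ are conjugate over $F$. As $F$ is complete, conjugate elements have the same valuation. By Lemma~\ref{chi}(ii), it suffices to treat one such $P$, with $\phi$ replaced by its diagonal block. This block acts on $H(P)$ as the restriction of $\phi$.

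We may also assume that $d$ vanishes on $P/(x,y,e)P$. Otherwise, there is a homogeneous $b$ such that $b$ and $db$ are part of a basis. They span a trivial subfactorization $G$. Let $\pi:P\to G$ be a homogeneous retraction of modules, and let $h$ be the odd linear map on $G$ with $h(db)=b$ and $h(b)=0$. Then $[d,h\pi]$ is a retraction of factorizations. So $G$ is a direct summand, and it contributes neither to $\chi$ nor to $H(P)$.

Now $H(P)$ is the $F$-span of a homogeneous basis of $P$. Choose integers $\alpha_i$, $\beta_j$ and $\gamma$ with
\[
m_i\alpha_i\leq v(\bar\lambda_i),\qquad n_j\beta_j\leq v(\mu_j),\qquad\gamma\leq v(\bar\phi).
\]
Apply the substitution $x_i\mapsto z^{-\alpha_i}x_i$, $e_i\mapsto z^{-m_i\alpha_i}e_i$, $y_j\mapsto z^{-\beta_j}y_j$, and multiply $\phi$ by $z^{-\gamma}$. The substitution commutes with $\partial$. So we obtain a factorization $P'$, for the elements $z^{-n_j\beta_j}\mu_j\in R$, and an endomorphism $\phi'$. We have
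\begin{equation}\label{scale}
\chi(P',\phi')=z^{-\gamma-\sum_i(m_i-1)\alpha_i-\sum_j\beta_j}\,\chi(P,\phi).
\end{equation}

Each $e_i$ has the same weight as $d$. Therefore the matrices $\Theta_+'$ and $\phi'$ are block triangular when the basis is ordered by weight. Their diagonal parts are $\sum_ie_iz^{-m_i\alpha_i}\lambda_i$ and $z^{-\gamma}\phi$, where $\lambda_i$ and $\phi$ stand for the operators on $H(P)$. The operators $z^{-m_i\alpha_i}\lambda_i$ and $z^{-\gamma}\phi$ commute and have integral eigenvalues, so they stabilize a common $R$-lattice in each homogeneous component of $H(P)$. Choose bases of these lattices. Then multiply the basis vectors by powers of $z$ which grow quickly enough with the weight, so that the off-diagonal entries become integral too.

By Proposition~\ref{integral}, $\chi(P',\phi')\in R$. The claim now follows from \eqref{scale}, on taking $\alpha_i$, $\beta_j$ and $\gamma$ as large as allowed.
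\end{proof}

\begin{prop}\label{form}
There are a finite extension $K$ of $K_0$, non-zero elements $\lambda_1,\dots,\lambda_r\in K$ and a non-zero form $\omega\in\Omega^s_K$ with the following properties.
\begin{enumerate}[$($i$)$]
\item We have $K=K'(\mu_1)$, where $K'$ has transcendence degree $s-1$ and contains all $\lambda_i/\mu_1$ and $\mu_j/\mu_1$. If $m_i=2$, then $\lambda_i/\lambda_1$ is a square in $K'$.
\item For every divisorial valuation $v$ of $K$ and every admissible $(\lambda',\mu')$,
\begin{equation}\label{key}
a_v(\omega)\ \geq\ \sum_i\Big(1-\frac1{m_i}\Big)v(\lambda_i')+\sum_j\frac{v(\mu_j')}{n_j}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be the $K_0$-algebra of endomorphisms of $Q\otimes K_0$ generated by $\psi$, the $\lambda_i$, and the products $\kappa_1\kappa_i$ for $m_i=2$. Its image in $\End(H(Q\otimes K_0))$ is commutative, by Subsection~\ref{s-eis}. By Lemma~\ref{estimate}, $\chi$ factors through the quotient of this image by its nilradical, which is a product of fields. Since $\chi(\psi)\neq0$, the restriction of $\chi$ to one of these fields is non-zero. Call this field $K$, and keep the notation $\lambda_i$ for the images in $K$. By (V2), there is a unique non-zero $\omega$ such that
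\[
\chi(f)\,d\mu=\mathrm{Tr}(f\omega)\qquad\text{for all }f\in K.
\]

We prove (ii). Denote the right hand side of \eqref{key} by $c(v)$, and let $v_0$ be the restriction of $v$ to $K_0$. It is again divisorial. Apply Lemma~\ref{estimate}, in the coordinates of Lemma~\ref{coord}(ii), to an element of $E$ which maps to $f$ in $K$ and to $0$ in the other fields. This gives
\begin{equation}\label{push}
a_{v_0}(\mathrm{Tr}(f\omega))\geq\min_{v'}\big(v'(f)+c(v')\big),
\end{equation}
where $v'$ runs through the extensions of $v_0$ to $K$. In particular, no $\lambda_i$ is zero, since otherwise $\mathrm{Tr}(f\omega)$ would vanish for all $f$.

By weak approximation, choose $g\in K$ with $v(g)=-a_v(\omega)$, and with $v'(g)+c(v')>0$ for all $v'\neq v$. Then $g\omega$ has a pole at $v$. By (V2), there is an element $u$, integral at all $v'$, such that $\mathrm{Tr}(ug\omega)$ has a pole at $v_0$. So the left hand side of \eqref{push} is non-positive for $f=ug$. The minimum must then be attained at $v$, and $0\geq v(ug)+c(v)\geq-a_v(\omega)+c(v)$. This is \eqref{key}.

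For (i), recall that $Q$ is graded by degree. The generators of $E$ act on the finitely generated graded $\Bbbk[\mu]$-module $H(Q)$, with $\psi$ of degree $0$ and the others of degree $2$. Minimal primes of a graded ring are homogeneous. So $K$ is the fraction field of a graded domain which is finite over $\Bbbk[\mu]$ and generated in degrees $0$ and $2$. Let $K'$ be the field of homogeneous fractions of degree $0$. If $m_i=2$, then also $m_1=2$, and $\lambda_i/\lambda_1=(\kappa_1\kappa_i/\lambda_1)^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(iv)}
By (S3), blocks with isomorphic defect groups are separably equivalent, and it remains to treat two separably equivalent group algebras $A$ and $B$ of abelian $p$-groups.

The two groups have the same rank. Indeed, the trivial $B$-module is a summand of $N\otimes_AM\otimes_B\Bbbk$, and $N\otimes_A-$ is exact and preserves projective modules. So the complexity of the trivial $B$-module, which is the rank of its group, is at most the rank of the other group, and conversely. We may thus assume that $A=D_\bm$ and $B=D_\bn$, with $r=s\geq1$.

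Theorem~\ref{main}(iii), applied in both directions, gives
\begin{equation}\label{total}
\sum_i\frac1{m_i}=\sum_j\frac1{n_j}.
\end{equation}
This settles the case $r=1$, so let $r\geq2$. By \eqref{total}, Proposition~\ref{form} applies, and it also applies with $\bm$ and $\bn$ interchanged.

Let $e(\bm)$ be the number of entries of $\bm$ equal to $2$ if there are any, and let $e(\bm)=1$ otherwise. Choose a general closed point $o$ on a smooth model of $K'$, with maximal ideal $\mathfrak{m}$. Then $\lambda_1/\mu_1$ is a unit at $o$, and $\omega$ has neither a zero nor a pole at the generic point of the curve $\{o\}\times\mathbb{G}_m$ with coordinate $\mu_1$. Subtracting multiples of $\lambda_1$ and $\mu_1$, we obtain admissible $(\lambda',\mu')$ with
\[
\lambda_i'/\lambda_1\in\mathfrak{m}\quad(i\geq2),\qquad\mu_j'/\mu_1\in\mathfrak{m}\quad(j>e(\bn)).
\]
For $2\leq i\leq e(\bm)$ we have $p=2$, and Proposition~\ref{form}(i) gives $\lambda_i'/\lambda_1=g_i^2$ with $g_i\in\mathfrak{m}$.

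For a subspace $U\subseteq\mathfrak{m}/\mathfrak{m}^2$, choose $r-1$ regular parameters at $o$, some of which give a basis of $U$. Let $v_U$ be the monomial valuation which gives weight $2$ to these and weight $1$ to the others. An element of $\mathfrak{m}$ has value at least $1$, and at least $2$ if its class lies in $U$. By (V1),
\[
a_{v_U}(\omega)=r-1+\dim U .
\]

First take $U=0$. Then \eqref{key} gives
\begin{equation}\label{first}
r-1\ \geq\ (e(\bm)-1)+\sum_{i>e(\bm)}\Big(1-\frac1{m_i}\Big)+\sum_{j>e(\bn)}\frac1{n_j}.
\end{equation}
This says that $\sum_{j>e(\bn)}1/n_j\leq\sum_{i>e(\bm)}1/m_i$. By symmetry, equality holds here and in \eqref{first}. Now \eqref{total} gives $\sum_{i\leq e(\bm)}1/m_i=\sum_{j\leq e(\bn)}1/n_j$. The left hand side is $1/m_1<\frac12$ if $m_1>2$, and $e(\bm)/2$ otherwise. Hence $e(\bm)=e(\bn)=:e$, and $m_i=n_i$ for $i\leq e$.

Next let $e\leq k<r$. Choose $U$ of dimension $(e-1)+(r-k)$ which contains the classes of $g_2,\dots,g_e$ and of the $\lambda_i'/\lambda_1$ with $i>k$. It has codimension $k-e$. Consider the classes of the $\mu_j'/\mu_1$, for $j>e$, modulo $U$. At most $k-e$ of them are independent of their predecessors. So, after a further admissible change, at least $r-k$ of them lie in $U$. As the numbers $1/n_j$ are non-increasing, their sum over these indices is at least $\sum_{j>k}1/n_j$.

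Apply \eqref{key} to $v_U$, and subtract the equality \eqref{first}. We get
\[
(e-1)+(r-k)\ \geq\ (e-1)+\sum_{i>k}\Big(1-\frac1{m_i}\Big)+\sum_{j>k}\frac1{n_j}.
\]
That is, $\sum_{j>k}1/n_j\leq\sum_{i>k}1/m_i$. By symmetry, equality holds for all $k\geq e$, and therefore $\bm=\bn$.

This proves Theorem~\ref{main}(iv).

\end{document}
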